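\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vb}{V_{\rm b}}
\newcommand{\Vc}{V_{\rm c}}
\newcommand{\nb}{n_{\rm b}}

\begin{document}

\title{A sharp asymptotic count of the finite subgroups of $\GL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

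\begin{abstract}
We prove that $\GL_n(\Z)$ has $2^{n^2/2+o(n^2)}$ conjugacy classes of finite subgroups. This determines the growth of the number of arithmetic crystal classes. The proof gives a quantitative Jordan--Zassenhaus theorem, which is sharp for representations without large multiplicities, and shows that a finite subgroup of $\GL_n(\Q)$ has at most $2^{n^2/4+o(n^2)}$ subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Jordan \cite{Jor} proved in 1880 that the finite subgroups of $\GL_n(\Z)$ fall into finitely many conjugacy classes. These are the \emph{arithmetic crystal classes}. They classify the symmorphic space groups, and the possible Galois actions on the character lattice of an $n$-dimensional algebraic torus. Their number $z_n$ has been computed for $n\le6$, where it equals $2,13,73,710,6079,85308$, see \cite{BBNWZ,PS}. It is an old question how fast such crystallographic counts grow with the dimension. Schwarzenberger \cite{Schw} constructed $2^{n^2-o(n^2)}$ space groups, and Buser \cite{Bus} gave a doubly exponential upper bound for the number of space groups, and thus for $z_n$. We have found no upper bound of the form $2^{O(n^2)}$ for $z_n$ in the literature.

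In this paper we determine the exponent:
\begin{equation}\label{main}
\lim_{n\to\infty}\frac{\log_2 z_n}{n^2}=\frac12,
\end{equation}
see Theorem~\ref{THM1}. An arithmetic class consists of a finite group and a lattice on which it acts, and in the extremal examples each of the two contributes a factor $2^{n^2/4}$. For the upper bound we split the rational representation into two parts. The \emph{bulk} collects the constituents whose multiplicity lies below a cut-off which diverges with $n$. The \emph{condensate} collects the few constituents of larger multiplicity. If the bulk has dimension $\nb$, then there are at most $2^{n^2/2-\nb^2/4+o(n^2)}$ lattices, see Theorem~\ref{THM2}. Only a small group can act on the condensate, and this leaves at most $2^{\nb^2/4+o(n^2)}$ choices for the group, by Theorem~\ref{THM3}. The dimension $\nb$ cancels in the product.

The closest earlier work concerns permutation groups. Pyber \cite{Pyb} showed that $\Sym(n)$ has $2^{O(n^2)}$ subgroups and conjectured the number $2^{n^2/16+o(n^2)}$, which Roney-Dougal and Tracey \cite{RT} recently confirmed. Applied to $\Sym(2n)$, their theorem gives Theorem~\ref{THM3} for groups of signed permutation matrices, with a better error term. It does not cover other rational matrix groups, and lattices play no role in it. Like \cite{RT}, we reduce to soluble groups by a theorem of Aschbacher and Guralnick, but our count of soluble groups is different. For lattices, the finiteness theorem is due to Zassenhaus \cite{Zas}, and Lipnowski and Tsimerman \cite{LT} obtained bounds with a quadratic exponent for lattices stable under a Frobenius operator. We trap both lattices and groups in small families of containers, in the spirit of Kleitman and Winston \cite{KW}.

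Section~\ref{sec-setup} fixes the setting, and Section~\ref{sec-quoted} lists the theorems we use. The results are stated in Section~\ref{sec-results} and proved in Section~\ref{sec-proofs}. Two auxiliary facts on rational matrix groups are proved in the appendices.

\subsection{Lattices, bulk and condensate}\label{sec-setup}
Let $G$ be a finite group and $V$ a $\Q G$-module of dimension $n$. A \emph{lattice} in $V$ is a finitely generated $\Z G$-submodule which spans $V$. We write $h_G(V)$ for the number of isomorphism classes of $\Z G$-modules among the lattices in $V$. Put
\[
m=m_n=\lceil n^{9/10}\rceil,\qquad V=\Vb\oplus\Vc,\qquad \nb=\dim\Vb,
\]
where $\Vb$ is the sum of the isotypic components of multiplicity at most $m$, and $\Vc$ is the sum of the others. The dimensions of the distinct irreducible constituents of $\Vc$ add up to at most $n^{1/10}$.

\subsection{Quoted results}\label{sec-quoted}
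We use the following theorems. Those in (Q7) depend on the classification of finite simple groups.

\begin{enumerate}[(Q1)]
\item (Minkowski \cite{Min}.) A finite subgroup of $\GL_n(\Q)$ has order $2^{O(n\log n)}$. Its Sylow $2$-subgroups have order at most $4^n$, and no prime larger than $n+1$ divides its order. On a finite subgroup of $\GL_n(\Z)$, the kernel of reduction modulo $2$ is a $2$-group.
\item (Banaszczyk \cite{Ban}.) If the shortest nonzero vectors of a Euclidean lattice of rank $d$ have length $1$, then its dual contains $d$ linearly independent vectors of length at most $d$.
\item (R\'onyai, Babai and Ganapathy \cite{RBG}.) A list of $M$ polynomials of degree at most $2$ in $k$ variables has at most $\binom{2M+k}{k}\le(2M+1)^k$ zero patterns. A zero pattern is the set of those members of the list which vanish at a given point.
\item (Schlichting \cite{Schl}; Bergman and Lenstra \cite{BL}.) There is a function $f$ with the following property. If $H\le G$ and $[H:H\cap H^g]\le k$ for all $g\in G$, then $G$ has a normal subgroup $N$ with $[H:H\cap N]\le f(k)$ and $[N:H\cap N]\le f(k)$.
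\item (Detomi and Shumyatsky \cite{DS}.) Let $A$ be a subgroup of a finite group $K$, and suppose that uniform independent elements of $A$ and $K$ commute with probability at least $\varepsilon$. Then there are $T\trianglelefteq K$ and $B\le A$ such that $[K:T]$, $[A:B]$ and the order of $[T,B]$ are bounded in terms of $\varepsilon$.
\item A group of order $p^r$ has at most $4p^{k(r-k)}$ subgroups of order $p^k$, see \cite[Lemma~2.4]{RT}. A $p$-subgroup $P$ of $\Sym(e)$ satisfies $|P/P'|\le p^{e/p}$ \cite{KP}. A soluble completely reducible subgroup of $\GL_n(\F_2)$ has order at most $2^{9n/4}$ \cite{Pal,Wol}.
\item Every finite group is generated by a soluble subgroup and one further element \cite{AG}. There is an absolute constant $c$ such that a finite group $K$ has at most $|K|^c$ maximal soluble subgroups \cite{BPS}, and such that, for $q$ prime, $\GL_w(\F_q)$ has at most $q^{ctw}$ conjugacy classes of irreducible subgroups generated by $t$ elements \cite[Proposition~6.1]{JP}.
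\end{enumerate}

\subsection{Notations}
Logarithms are to base $2$, and implied constants are absolute unless we say otherwise. We write $\Sub(K)$ for the number of subgroups of a finite group $K$, and $K'$ for its derived subgroup. Define $r_p(K)$ and $\nu(K)\ge0$ by
\[
|K/K'|=\prod_p p^{r_p(K)},\qquad \nu(K)^2=\sum_p r_p(K)^2\log p .
\]
For an abelian group $A$, (Q6) gives
\begin{equation}\label{abelian}
\Sub(A)\le|A|^3\,2^{\nu(A)^2/4},\qquad\text{and clearly}\quad \nu(A)\le\log|A| .
\end{equation}
A group of order at most $2^\ell$ is generated by at most $\ell$ elements. Counting its homomorphisms to $\Sym(R)$ shows that it has at most $(R!)^\ell$ subgroups of index at most $R$. It is generated by any such subgroup together with at most $\log R$ elements.

\section{Results}\label{sec-results}

\begin{theorem}[\textbf{Arithmetic crystal classes}]\label{THM1}
The number $z_n$ of conjugacy classes of finite subgroups of $\GL_n(\Z)$ satisfies
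\[
2^{n^2/2-O(n\log n)}\le z_n\le 2^{n^2/2+o(n^2)} .
\]
\end{theorem}

The upper bound combines the next two theorems, which count lattices and groups separately.

\begin{theorem}[\textbf{Quantitative Jordan--Zassenhaus theorem}]\label{THM2}
For every finite group $G$ and every $\Q G$-module $V$ of dimension $n\ge2$,
\[
\log h_G(V)\le\frac{n^2}{2}-\frac{\nb^2}{4}+O\Big(\frac{n^2}{(\log n)^{1/4}}\Big).
\]
In particular $h_G(V)\le2^{n^2/4+o(n^2)}$ if all multiplicities in $V$ are at most $n^{9/10}$.
\end{theorem}

\begin{theorem}[\textbf{Subgroups of rational matrix groups}]\label{THM3}
Uniformly over the finite subgroups $\Gamma$ of $\GL_n(\Q)$,
\[
\Sub(\Gamma)\le2^{n^2/4+o(n^2)} .
\]
\end{theorem}

A \emph{Bravais group} is the stabiliser in $\GL_n(\Z)$ of a positive definite real quadratic form. The conjugacy classes of Bravais groups are the \emph{Bravais types} of lattices. The number of \emph{parameters} of a type is the dimension of the space of invariant quadratic forms.

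\begin{cor}[\textbf{Bravais types}]\label{Cor}
There are $2^{n^2/4+o(n^2)}$ Bravais types in dimension $n$ with at most $\frac12n^{9/5}$ parameters.
\end{cor}

\begin{remark}
\begin{enumerate}[(a)]
\item The group $\{\pm1\}^n$ of diagonal sign matrices attains the exponent $n^2/4$ in both Theorem~\ref{THM2} and Theorem~\ref{THM3}, see Section~\ref{sec-lower}.
\item Theorem~\ref{THM2} does not use the classification of finite simple groups, and its bound does not involve $|G|$. The error term in Theorems~\ref{THM1} and~\ref{THM3} is not explicit, because we use (Q4) and (Q5) only qualitatively.
\item We do not know whether $h_G(V)\le2^{n^2/4+o(n^2)}$ holds for arbitrary multiplicities. If it does, the restriction on the parameters can be dropped from Corollary~\ref{Cor}. Our results place the total number of Bravais types between $2^{n^2/4-o(n^2)}$ and $2^{n^2/2+o(n^2)}$.\hfill$\diamond$
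\end{enumerate}
\end{remark}

\section{Proofs}\label{sec-proofs}

We count lattices in Section~\ref{sec-lattices} and subgroups in Section~\ref{sec-groups}. The two counts are independent of each other and are combined in Section~\ref{sec-main}.

\subsection{Proof of the lattice bound, Theorem~\ref{THM2}}\label{sec-lattices}

The idea is to describe a lattice by $o(n^2)$ bits so precisely that only a subgroup of an abelian group of order at most $2^n$ remains to be chosen. This works for the bulk. The condensate is then added one constituent at a time.

\subsubsection{Three lemmas}
The first lemma is the source of the base $2$. For cyclic groups it is the inequality $|\det(g-1)|\le2^r$. The general case may well be known.

\begin{lemma}[Fixed points]\label{L-fixed}
Let a finite group $G$ act on a free abelian group $X$ of rank $r$. If $X^G=0$, then $G$ has at most $2^r$ fixed points on $(X\otimes\Q)/X$. In all cases $|H^1(G,X)|\le2^r$.
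\end{lemma}

\begin{proof}
Suppose $X^G=0$, and let $F=\{y\in X\otimes\Q: y-gy\in X\text{ for all }g\in G\}$. Write $\mathbb E$ for the average over $g\in G$. Since $\mathbb E\,gy=0$, we have $X\subset F\subset|G|^{-1}X$. For an invariant inner product,
\[
y=\mathbb E\,(y-gy),\qquad \mathbb E\,|y-gy|^2=2|y|^2 .
\]
Let $x$ lie in the Voronoi cell of $X$, that is, $2\langle x,z\rangle\le|z|^2$ for all $z\in X$. Then for $y\in F$,
\[
\langle x,y\rangle=\mathbb E\langle x,y-gy\rangle\le\tfrac12\mathbb E|y-gy|^2=|y|^2 .
\]
So $x/2$ lies in the Voronoi cell of $F$. Comparing volumes gives $[F:X]\le2^r$. Moreover $H^1(G,X)\cong F/X$. For general $X$ we have $H^1(G,X^G)=\Hom(G,X^G)=0$, so $H^1(G,X)$ embeds in $H^1(G,X/X^G)$, and $X/X^G$ is free abelian without nonzero invariants.
\end{proof}

The second lemma is an analogue for modules of Flanders' theorem \cite{Fla} on spaces of matrices of bounded rank.

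\begin{lemma}[Sampling]\label{L-sample}
Let $X$ be a finite $\Z G$-module and $u\ge1$ an integer. There is a submodule $X_0$, generated by at most $u^{-1}\log|X|+2u$ elements, such that the ideal $\Ann(X/X_0)$ has index at most $2^{2u^2}$ in $\Z G$.
\end{lemma}

\begin{proof}
Factor out cyclic submodules of order larger than $2^u$ for as long as possible. This uses at most $u^{-1}\log|X|$ generators, so we may assume $|\Z Gx|\le2^u$ for all $x\in X$.

Choose $a_1,\dots,a_s\in\Z G$ and $x_1,\dots,x_s\in X$, with $s$ maximal, such that
\[
a_ix_j=0\quad(j<i),\qquad z_i:=a_ix_i\notin\sum_{j<i}\Z Gx_j .
\]
By maximality, the left ideal $\bigcap_j\Ann(x_j)$ maps $X$ into $\sum_j\Z Gx_j$. Its index is at most $2^{us}$. It therefore suffices to show $s\le2u$.

Consider $x=\sum_j\varepsilon_jx_j$ with $\varepsilon_j\in\{0,1\}$, and let $W_i$ be the subgroup generated by the $a_jx$ with $j>i$. The element $a_ix$ depends only on $\varepsilon_i,\dots,\varepsilon_s$, and changing $\varepsilon_i$ changes it by $\pm z_i$. Choose $\varepsilon_s,\dots,\varepsilon_1$ in this order, so that $a_ix\notin W_i$ whenever $z_i\notin W_i$. Since $W_0\subset\Z Gx$ has order at most $2^u$, at most $u$ indices satisfy $z_i\notin W_i$. For the other indices $z_i\in W_0$. No $z_i$ lies in the subgroup generated by its predecessors, so there are at most $u$ of these as well.
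\end{proof}

\begin{lemma}[Trimming]\label{L-trim}
Let $Y$ be a finite abelian group and $Y_0$ a subgroup generated by $\kappa$ elements. There are at most $|Y|^{2\kappa}$ pairs of subgroups $Z\le Z^+$, each with $[Z^+:Z]\le[Y:Y_0]$, such that every subgroup $X$ of $Y$ satisfies $Z\le X\le Z^+$ for one of the pairs.
\end{lemma}

\begin{proof}
The group $Z=X\cap Y_0$ is generated by $\kappa$ elements. The group $(X+Y_0)/X$ embeds in $(\Q/\Z)^\kappa$. Extend such an embedding to a homomorphism $Y\to(\Q/\Z)^\kappa$ vanishing on $X$, and let $Z^+$ be its kernel. Then $Z^+\cap Y_0=Z$, so $Z^+/Z$ embeds in $Y/Y_0$. The pair is determined by $\kappa$ elements and $\kappa$ characters of $Y$.
\end{proof}

\subsubsection{The bulk}

\begin{prop}\label{P-bulk}
Let $n$ be sufficiently large. If $V$ is a $\Q G$-module of dimension $d\le n$ with all multiplicities at most $m=m_n$, then
\[
\log h_G(V)\le\frac{d^2}{4}+O\Big(\frac{n^2}{(\log n)^{1/4}}\Big).
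\]
\end{prop}

\begin{proof}
We may assume that $d\ge1$ and that $G$ acts faithfully, so $\log|G|=O(n\log n)$ by (Q1). Both $V$ and its dual are quotients of $(\Q G)^m$. Let $L$ be a lattice in $V$. We record a sequence of data about $L$. A datum is called \emph{cheap} if, given the earlier data, it has $2^{O(n^2/(\log n)^{1/4})}$ possible values.

\medskip
\noindent\textbf{Step 1: A container of index $n^{6n}$.}
There is a $G$-invariant inner product on $V\otimes\R$ for which the shortest nonzero vectors of $L$ have length $1$ and span $V$. This is Ash's well-rounded retraction \cite{Ash}. Indeed, start from any invariant inner product with minimum $1$. The span $U$ of the shortest vectors is invariant. If it is proper, shrink the inner product on $U^\perp$ until a lattice vector outside $U$ reaches length $1$, and repeat. By (Q2), the dual lattice $L^*$ then contains $d$ independent vectors of length at most $d$.

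Since $V$ is generated by $m$ elements, there is a nonzero polynomial of degree $d$ on $V^m$, namely a suitable determinant, such that every $m$-tuple at which it does not vanish generates $V$. It cannot vanish on a whole grid $\{0,\dots,d\}^{md}$. Taking coordinates with respect to $d$ independent shortest vectors, we find generators $v_1,\dots,v_m\in L$ of $V$ with $|v_j|\le d^2$. In the same way there are generators $y_1,\dots,y_m\in L^*$ of the dual module with $|y_i|\le d^3$. All the numbers
\begin{equation}\label{array}
y_i(gv_j),\qquad 1\le i,j\le m,\quad g\in G,
\end{equation}
are integers of absolute value at most $n^5$.

The array \eqref{array} is determined by its entries for at most $n^2$ fixed elements $g$ which span the image of $\Q G$ in $\End(V)$. It is therefore determined by the zero pattern of the $n^{O(1)}$ polynomials $y_i(gv_j)-s$, with $g$ among these elements and $|s|\le n^5$. These are quadratic in the $2md$ coordinates of the $v_j$ and $y_i$. By (Q3) there are $2^{O(mn\log n)}$ arrays, so the array is cheap. Put
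\[
L_0=\sum_j\Z Gv_j,\qquad L^+=\{x\in V: y_i(gx)\in\Z\text{ for all }i,g\}.
\]
Then $L_0\subset L\subset L^+$. Choose $d$ independent vectors among the $gv_j$ and $d$ independent functionals among the $y_i\circ g$. The determinant of their pairing is a multiple of $[L^+:L_0]$, so
\[
[L^+:L_0]\le n^{6n}.
\]
A relation $\sum_ja_jv_j=0$ with $a_j\in\Q G$ holds if and only if all functionals $y_i\circ g$ vanish on the sum. So the array determines the relations among the $v_j$. Consequently two systems $(v_j,y_i)$ with the same array differ by an automorphism of the module $V$. After replacing $L$ by an isomorphic lattice, we may assume that $L_0$ and $L^+$ depend only on the array.

\medskip
\noindent\textbf{Step 2: A short element in the annihilator.}
Apply Lemma~\ref{L-sample} to $L/L_0$ with $u=\lceil\log^3n\rceil$. We obtain a lattice $L_1$ with $L_0\subset L_1\subset L$ and an ideal $I$ with $IL\subset L_1$. The index of $I$ is less than $2^s$, where $s=2u^2+1$. The lattice $L_1$ is specified by $O(n/\log^2n)$ elements of $L^+/L_0$, so it is cheap.

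Fix an invariant rational inner product on $V$, independent of $L$. Let $U\subset V$ be any subspace of dimension $e\ge4s^4m$, and let $P$ be the orthogonal projection onto $U$. We claim that $I$ contains an element
\begin{equation}\label{short}
b=\sum_{i=1}^s\varepsilon_ig_i,\qquad \varepsilon_i\in\{0,\pm1\},\ g_i\in G,\qquad\text{with}\quad \dim bU\ge\frac{e}{2s}.
\end{equation}
A complex irreducible character $\chi$ occurs in $V\otimes\mathbb C$ with multiplicity $m_\chi\le m\chi(1)$. Decompose $V\otimes\mathbb C$ orthogonally into irreducibles, and let $P_\chi$ be the sum of the $m_\chi$ diagonal blocks of $P$ belonging to $\chi$. For uniform $g\in G$, Schur orthogonality and the Cauchy--Schwarz inequality give
\[
\mathbb E\,\tr(Pg)^2=\sum_\chi\frac{\|P_\chi\|_{\rm HS}^2}{\chi(1)}\le m\|P\|_{\rm HS}^2=me .
\]
Summing over pairs of independent uniform elements, we find $g_1,\dots,g_s$ with
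\[
|\tr(Pg_i^{-1}g_j)|\le s\sqrt{me}\le\frac{e}{2s}\qquad(i\ne j).
\]
Two of the $2^s$ subset sums of the $g_i$ are congruent modulo $I$. Let $b$ be their difference, and let $k\ge1$ be the number of its nonzero coefficients $\varepsilon_i$. The operator norm of $b$ is at most $k$, while
\[
\|bP\|_{\rm HS}^2=\sum_{i,j}\varepsilon_i\varepsilon_j\tr(Pg_i^{-1}g_j)\ge ke-\frac{k^2e}{2s}\ge\frac{ke}{2}.
\]
Hence $bP$ has rank at least $e/(2k)$, which proves the claim.

Apply the claim repeatedly, taking for $U$ the common kernel of the elements found so far. After $J=O(s\log n)$ steps we have $b_1,\dots,b_J\in I$ of the form \eqref{short} whose common kernel has dimension less than $4s^4m$. Let $b\mapsto b^*$ be the involution of $\Z G$ induced by $g\mapsto g^{-1}$, and put
\[
c=\sum_{j=1}^Jb_j^*b_j\in I .
\]
On $V$ this is a positive semidefinite self-adjoint operator of norm $(\log n)^{O(1)}$, and $\dim\ker c<4s^4m$. It is specified by $(\log n)^{O(1)}$ signs and elements of $G$, so it is cheap.

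\medskip
\noindent\textbf{Step 3: A container of index $(\log n)^{O(n)}$.}
The group $L/L_1$ is contained in
\[
Y=\{x\in L^+:cx\in L_1\}/L_1 .
\]
Let $Y_0$ be the image of $L^+\cap\ker c$ in $Y$. It is generated by fewer than $4s^4m$ elements. The map $x\mapsto cx$ embeds $Y/Y_0$ in $(L_1\cap cV)/cL_1$. Therefore
\[
[Y:Y_0]\le[L_1\cap cV:c(L_1\cap cV)]=\det(c|_{cV})\le(\log n)^{O(n)} .
\]
Since $|Y|\le n^{6n}$, the pair provided by Lemma~\ref{L-trim} is cheap. It gives subgroups $M\subset L\subset M^+$ with $\log[M^+:M]=O(n\log\log n)$. Put $L_2=\Z G\cdot M\subset L$.

\medskip
\noindent\textbf{Step 4: A container of index $2^d$.}
Apply Lemma~\ref{L-sample} to $L/L_2$, now with $u=\lceil(\log n)^{1/3}\rceil$. We obtain a lattice $L_3\subset L$ and an ideal $I_3$ with $I_3L\subset L_3$, of index at most $R=2^{2u^2}=n^{o(1)}$. The lattice $L_3$ is specified by $O(u^{-1}n\log\log n)$ elements of $M^+/L_2$. This takes $O(u^{-1}n^2(\log\log n)^2)$ bits, so $L_3$ is cheap.

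The subgroup $N=\{g\in G:g-1\in I_3\}$ is normal of index at most $R$. It is cheap, because $(R!)^{\log|G|}=2^{n^{1+o(1)}}$. The fixed space $V^N$ is a quotient of $\Q[G/N]^m$, so its dimension is at most $mR$. Now $L/L_3$ is contained in
\[
\widetilde Y=\{x\in L^+:(g-1)x\in L_3\text{ for all }g\in N\}/L_3 .
\]
Let $\widetilde Y_0$ be the image of $L^+\cap V^N$. Then $\widetilde Y/\widetilde Y_0$ embeds in the group of $N$-fixed points on $V/(V^N+L_3)$. The module $V/V^N$ has no nonzero $N$-invariants, so Lemma~\ref{L-fixed} gives $[\widetilde Y:\widetilde Y_0]\le2^d$. Lemma~\ref{L-trim}, with $\kappa\le mR$, now places $L$ between two cheap subgroups whose quotient has order at most $2^d$. By \eqref{abelian} at most $2^{d^2/4+3d}$ possibilities for $L$ remain.
\end{proof}

\subsubsection{The condensate}

\begin{proof}[Proof of Theorem~\ref{THM2}]
Let $U$ be a $\Q G$-module of dimension $k$ and $W$ a submodule of dimension $w$. A lattice in $U$ is an extension of a lattice $X_2$ in $U/W$ by a lattice $X_1$ in $W$. Such extensions are classified by $H^1(G,\Hom_\Z(X_2,X_1))$. By Lemma~\ref{L-fixed},
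\begin{equation}\label{peel}
h_G(U)\le 2^{w(k-w)}h_G(W)\,h_G(U/W),\qquad\text{where}\quad w(k-w)\le\frac{k^2-(k-w)^2}{2}.
\end{equation}
If $W$ is irreducible, Proposition~\ref{P-bulk} gives $\log h_G(W)=O(w^2)$. (For bounded $w$, apply it with a fixed large value of $n$.)

Use \eqref{peel} to remove the irreducible summands of $\Vc$ from $V$ one at a time. Their dimensions are at most $n^{1/10}$ and add up to at most $n$. The exponents telescope, and we get
\[
\log h_G(V)\le\frac{n^2-\nb^2}{2}+O(n^{11/10})+\log h_G(\Vb).
\]
Proposition~\ref{P-bulk} bounds the last term by $\nb^2/4+O(n^2/(\log n)^{1/4})$.
\end{proof}

\subsection{Proof of the subgroup bound, Theorem~\ref{THM3}}\label{sec-groups}

We first reduce the count of subgroups to abelian sections, that is, to abelian quotients of subgroups. In this subsection \emph{bounded} means bounded in terms of the integer $u$.

\begin{prop}\label{P-sections}
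For every integer $u\ge1$ there is a constant $C_u$ such that every group $K$ of order at most $2^\ell$ satisfies
\[
\Sub(K)\le2^{2\ell^2/u+C_u\ell}\max_A\Sub(A),
\]
where $A$ runs over the abelian sections of $K$.
\end{prop}

\begin{proof}
We may assume $\ell\ge1$. Let $G\le K$.

\medskip
\noindent\textbf{Step 1: A quotient with small subgroups.}
Choose elements $x_1,\dots,x_j\in G$, with $j\ge0$ arbitrary, so as to maximise $\log|H|-uj$ for $H=\langle x_1,\dots,x_j\rangle$. Then $j\le\ell/u$, and
\[
[\langle H,g_1,\dots,g_k\rangle:H]\le2^{uk}\qquad\text{for all }k\text{ and all }g_1,\dots,g_k\in G.
\]
In particular $[H:H\cap H^g]\le2^u$ for every $g\in G$. Let $N\trianglelefteq G$ be given by (Q4), and put $a=f(2^u)$. Every subgroup of $\bar G=G/N$ generated by $k$ elements has order at most $a2^{uk}$.

\medskip
\noindent\textbf{Step 2: The quotient is almost abelian.}
Put $s=\lfloor f(4^u)\rfloor+1$ and take any $y_1,\dots,y_s\in\bar G$. Adjoin $i\ge0$ further elements, generating with the $y$'s a subgroup $S$ for which $\log|S|-2ui$ is maximal. Then $0\le\log a+u(s+i)-2ui$, so $i$ and $|S|$ are bounded. By maximality, $[\langle S,g\rangle:S]\le4^u$ for all $g\in\bar G$. Hence (Q4) gives a normal subgroup $N_S$ of $\bar G$ with $[S:S\cap N_S]<s$, whose order is at most a bounded number $\beta$. Two of the $y$'s lie in the same coset of $N_S$.

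Let $X$ be the set of elements of $\bar G$ with at most $\beta$ conjugates. We have shown that among any $s$ elements of $\bar G$ there are two, $y$ and $y'$, with $y^{-1}y'\in X$. A maximal set without such a pair has fewer than $s$ elements, and the corresponding translates of $X$ cover $\bar G$. Thus $|X|\ge|\bar G|/s$, and two random elements of $\bar G$ commute with probability at least $1/(s\beta)$.

Apply (Q5) to $\bar G$, and let $G_0$ be the preimage in $G$ of the resulting subgroup $T\cap B$. Then $[G:G_0]$ and $|G_0'N/N|$ are bounded. Since $[HN:H]\le a$, the group $H_1=\langle H,N,G_0'\rangle$ is generated by $H$ and boundedly many elements. The subgroup $D=H_1\cap G_0$ has bounded index in $H_1$. So there are at most $2^{\ell^2/u+O_u(\ell)}$ possibilities for $D$. As $G_0'\le D\le G_0$, the group $A=G_0/D$ is an abelian subgroup of $K_0=N_K(D)/D$.

\medskip
\noindent\textbf{Step 3: Locating the abelian subgroup.}
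Starting from $K_0$, pass to the centraliser of an element of $A$ for as long as this divides the order by more than $2^u$. After at most $\ell/u$ steps we reach a group $K_1\ge A$ in which every element of $A$ has at most $2^u$ conjugates. Given $D$, there are at most $2^{\ell^2/u}$ possibilities for $K_1$.

By (Q5) there are subgroups $T\trianglelefteq K_1$ and $B\le A$ of bounded index such that $E=[T,B]$ has bounded order. The group $E$ is a normal subgroup of $T$, and there are $2^{O_u(\ell)}$ possibilities for the pair $(T,E)$. Put $B_1=B\cap T$. Then $B_1E/E$ is a subgroup of the centre of $T/E$, which is an abelian section of $K$. Finally $B_1$ has bounded index in $B_1E$, and the preimage of $B_1$ in $G_0$ has bounded index in $G$. Given $B_1E$, this leaves $2^{O_u(\ell)}$ possibilities for $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM3}]
After conjugation we may assume $\Gamma\le\GL_n(\Z)$. By (Q7),
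\[
\Sub(\Gamma)\le|\Gamma|^{c+1}\max_S\Sub(S),
\]
where $S$ runs over the soluble subgroups of $\Gamma$. A Hall $2'$-subgroup of $S$ acts faithfully on $\F_2^n$ by (Q1), and completely reducibly by Maschke's theorem. So (Q1) and (Q6) give $|S|\le4^n\,2^{9n/4}\le2^{5n}$.

Every abelian section $A$ of $S$ satisfies $\nu(A)\le n$, by Lemma~\ref{L-nu} in Appendix~\ref{app-A}. Proposition~\ref{P-sections} and \eqref{abelian} now yield
\[
\log\Sub(\Gamma)\le\frac{n^2}{4}+\frac{50n^2}{u}+O_u(n\log n).
\]
Since $u$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Proof of the main count, Theorem~\ref{THM1}}\label{sec-main}

\subsubsection{Upper bound}\label{sec-upper}
Let $G$ be a finite subgroup of $\GL(L)$, where $L\cong\Z^n$, and put $V=L\otimes\Q$. By Lemma~\ref{L-few} there are $t=O(\log n)$ elements $h_1,\dots,h_t\in G$ which generate a subgroup $H$ with the same commutant as $G$, and with the same $\Q$-span $\Q[H]=\Q[G]$ in $\End(V)$. If $\langle\cdot,\cdot\rangle$ is a $G$-invariant inner product, every $H$-invariant bilinear form equals $\langle\varphi\,\cdot,\cdot\rangle$ for some $\varphi$ in the commutant. Such a form is therefore $G$-invariant. Hence $G$ is contained in the finite group
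\[
\Gamma=\{\gamma\in\GL(L)\cap\Q[H]:\gamma\text{ preserves every $H$-invariant quadratic form}\},
\]
which depends only on $H$ and $L$. The conjugacy class of $G$ is thus determined by three successive choices.

\begin{enumerate}[(i)]
\item The tuple $(h_1,\dots,h_t)$, up to conjugacy in $\GL(V)$. By Lemma~\ref{L-tuples} there are $2^{O(n\log^2n)}$ possibilities. This choice fixes the splitting $V=\Vb\oplus\Vc$ of the $\Q H$-module $V$.
\item The isomorphism class of the $\Z H$-lattice $L$. By Theorem~\ref{THM2} there are at most $2^{n^2/2-\nb^2/4+o(n^2)}$ possibilities.
\item A subgroup of $\Gamma$.
\end{enumerate}

As $\Gamma\subset\Q[H]$, the group $\Gamma$ preserves every $H$-submodule of $V$. Its action on $\Vc$ is determined by its action on one copy of each irreducible constituent of $\Vc$. These copies have total dimension at most $n^{1/10}$. By (Q1), the kernel $\Gamma_{\rm b}$ of the action on $\Vc$ satisfies $\log[\Gamma:\Gamma_{\rm b}]=O(n^{1/10}\log n)$. Every subgroup of $\Gamma$ is therefore generated by a subgroup of $\Gamma_{\rm b}$ and $O(n^{1/10}\log n)$ further elements. The group $\Gamma_{\rm b}$ acts faithfully on $\Vb$, so Theorem~\ref{THM3} gives, uniformly in $\nb\le n$,
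\[
\log\Sub(\Gamma)\le\log\Sub(\Gamma_{\rm b})+O(n^{11/10}\log^2n)\le\frac{\nb^2}{4}+o(n^2).
\]
Multiplying the three counts gives $z_n\le2^{n^2/2+o(n^2)}$.

\subsubsection{Lower bound}\label{sec-lower}
We use Construction~A of \cite{CS}. For a subspace $C\subset\F_2^n$ containing the all-one vector, put
\[
L_C=\{x\in\Z^n:x\bmod2\in C\}.
\]
This lattice is invariant under $\Delta=\{\pm1\}^n$, and it projects onto $\Z$ in each coordinate. Fix a subgroup $\Delta_0\le\Delta$ of rank $\lceil\log n\rceil$ on which the $n$ coordinate characters are distinct. Consider the pairs $(G,L_C)$ with $\Delta_0\le G\le\Delta$. The space $\F_2^k$ has at least $2^{\lfloor k^2/4\rfloor}$ subspaces, so there are at least
\[
2^{\lfloor(n-1)^2/4\rfloor}\cdot2^{\lfloor(n-\lceil\log n\rceil)^2/4\rfloor}=2^{n^2/2-O(n\log n)}
\]
such pairs.

Suppose $\varphi\in\GL_n(\Q)$ maps $L_C$ onto $L_{\widetilde C}$ and conjugates $G$ to $\widetilde G$. The coordinate axes are the isotypic components of both groups, so $\varphi$ is monomial. Its nonzero entries are $\pm1$, because both lattices project onto $\Z$ in each coordinate. So $(\widetilde G,\widetilde C)$ arises from $(G,C)$ by a permutation of the coordinates. Each arithmetic class is therefore represented by at most $n!$ pairs. This completes the proof of Theorem~\ref{THM1}.\qed

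\medskip
An isomorphism of $\Z\Delta$-modules between two lattices $L_C$ is diagonal, so it lies in $\Delta$. Hence $h_\Delta(\Q^n)\ge2^{\lfloor(n-1)^2/4\rfloor}$. Also $\Sub(\Delta)\ge2^{\lfloor n^2/4\rfloor}$. This is the sharpness claimed in Section~\ref{sec-results}.

\begin{proof}[Proof of Corollary~\ref{Cor}]
A Bravais group $G$ is the pointwise stabiliser of its space of invariant forms. With $H$ as in Section~\ref{sec-upper}, this is the space of $H$-invariant forms, so the type is determined by the choices (i) and (ii). A constituent of multiplicity $k$ contributes at least $k(k+1)/2$ parameters. The hypothesis thus forces $\nb=n$, and the upper bound follows from Theorem~\ref{THM2}.

For the lower bound, take positive reals $\lambda_1,\dots,\lambda_n$ which are linearly independent over $\Q$. A rational matrix preserving $\sum_i\lambda_ix_i^2$ preserves each $x_i^2$, so it lies in $\Delta$. Hence $\Delta$ is a Bravais group on each lattice $L_C$, with $n$ parameters. This gives at least $2^{\lfloor(n-1)^2/4\rfloor}/n!$ types.
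\end{proof}

\section*{Appendices}
\appendix

\section{Abelian sections of rational matrix groups}\label{app-A}

For $N\trianglelefteq K$ we have $r_p(K)\le r_p(N)+r_p(K/N)$, and hence $\nu(K)\le\nu(N)+\nu(K/N)$. If a finite group $K$ acts faithfully on $V_1\oplus V_2$, then the kernel of the action on $V_1$ acts faithfully on $V_2$. So a bound on $r_p$ or $\nu$ which is linear in the dimension only has to be checked for irreducible groups.

\begin{lemma}\label{L-p}
Let $p$ be a prime, and let $F=\Q$ or $F=\Q(\zeta_q)$ for an odd prime $q\ne p$. Let $P$ be a finite $p$-subgroup of $\GL_k(F)$. Then $r_p(P)\le k/(p-1)$ if $p$ is odd or $F=\Q$, and $r_2(P)\le5k/4$ in the remaining case.
\end{lemma}

\begin{proof}
We may assume that $P$ is irreducible and nontrivial. Take a system of imprimitivity with the largest possible number $e$ of blocks. Then $P$ embeds in $P_0\wr T$, where $T\le\Sym(e)$ is a $p$-group and $P_0\le\GL_{k/e}(F)$ is a nontrivial primitive irreducible $p$-group. By Clifford's theorem, every abelian normal subgroup of $P_0$ acts homogeneously and is thus cyclic. So either $P_0$ is cyclic, or $p=2$ and $P_0$ is generalised quaternion, or dihedral or semidihedral of order at least $16$ \cite[Theorem~5.4.10]{Gor}.

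Let $p^b$ be the order of $P_0$ in the cyclic case, and the order of a cyclic subgroup of index $2$ otherwise. The $p^b$-th cyclotomic polynomial is irreducible over $F$, so $k/e\ge p^{b-1}(p-1)$.

If $b=1$, then $P$ embeds in $\Sym(pe)$, and (Q6) gives $r_p(P)\le e\le k/(p-1)$. If $b\ge2$, every subgroup of $P_0$ has $r_p\le b$. Subadditivity and (Q6) then give
\[
r_p(P)\le\Big(b+\frac1p\Big)e\le\frac{b+1/p}{p^{b-1}}\cdot\frac{k}{p-1}.
\]
The first factor on the right is at most $1$, unless $p=b=2$, when it equals $5/4$. In that case $P_0$ is $C_4$ or $Q_8$. Over $\Q$, the faithful irreducible representation of $C_4$ is monomial, hence not primitive. That of $Q_8$ has dimension $4$, which gives $r_2(P)\le5k/8$.
\end{proof}

\begin{lemma}\label{L-nu}
Every abelian section $A$ of a finite subgroup of $\GL_n(\Q)$ satisfies $\nu(A)\le n$.
\end{lemma}

\begin{proof}
Let $K$ be a subgroup which is minimal among those mapping onto $A$. The kernel lies in the Frattini subgroup of $K$, so $K$ is nilpotent, and $\nu(A)\le\nu(K)$. It suffices to prove $\nu(K)\le n$ for irreducible nilpotent groups $K$. Here $r_p(K)$ equals $r_p$ of the Sylow $p$-subgroup. If $K$ is a $2$-group, we are done by Lemma~\ref{L-p}.

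Suppose that an odd prime $q$ divides $|K|$. A central element of order $q$ turns $\Q^n$ into a vector space over $\Q(\zeta_q)$ of dimension at most $n/2$, on which $K$ acts linearly. By Lemma~\ref{L-p}, $r_2(K)\le5n/8$, and $r_p(K)\le n/(2(p-1))$ for odd $p\ne q$. If $q$ is the only odd prime dividing $|K|$, we use $r_q(K)\le n/(q-1)$ and get
\[
\frac{\nu(K)^2}{n^2}\le\frac{25}{64}+\frac{\log3}{4}<1 .
\]
Otherwise $r_p(K)\le n/(2(p-1))$ for every odd $p$. Since $\log(2j+1)\le2\sqrt j$ for $j\ge1$,
\[
\frac{\nu(K)^2}{n^2}\le\frac{25}{64}+\frac14\sum_{j\ge1}\frac{\log(2j+1)}{4j^2}\le\frac{25}{64}+\frac{\zeta(3/2)}{8}<1 .\qedhere
\]
\end{proof}

\section{Groups with few generators}\label{app-B}

\begin{lemma}\label{L-few}
Let $t=\lceil2\log n\rceil+1$. Every finite subgroup $G$ of $\GL_n(\Q)$ has a subgroup $H$ generated by $t$ elements with the same commutant and the same $\Q$-span as $G$.
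\end{lemma}

\begin{proof}
Let $G$ act on $\End(\Q^n)$ by conjugation, with an invariant inner product. Let $U$ be the orthogonal complement of the invariants. For a subspace $W\subset U$ with orthogonal projection $P$, and for $g\in G$,
\[
\dim\{x\in W:gx=x\}\le\tr\Big(P\,\frac{2+g+g^{-1}}{4}\Big),
\]
because $(2+g+g^{-1})/4$ is positive semidefinite and is the identity on the fixed space of $g$. The average of the right-hand side over $G$ is $\frac12\dim W$. So the common fixed space in $U$ of $t$ independent uniform elements has expected dimension at most $n^22^{-t}<1$. For some choice it is zero, and then the commutants agree. The spans agree by the double centraliser theorem.
\end{proof}

\begin{lemma}\label{L-tuples}
For $n\ge2$, the $t$-tuples in $\GL_n(\Q)$ which generate a finite group fall into $2^{O(tn\log n)}$ classes under simultaneous conjugation.
\end{lemma}

\begin{proof}
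We count the rational representations with finite image of the free group of rank $t$. They are sums of irreducible ones, and $n$ has fewer than $2^n$ compositions. So it suffices to bound the number of irreducible ones of dimension $w\le n$ by $2^{O(tw\log n)}$.

Choose a prime $q$ with $n+1<q\le2n+2$. By (Q1) it does not divide the order of the image. Reduce an invariant lattice modulo $q$, and pick an irreducible constituent $U$. The image of the free group in $\GL(U)$ is irreducible, is generated by $t$ elements, and has order $2^{O(w\log n)}$ by (Q1). By (Q7) there are at most $wq^{ctw}$ possibilities for this image up to conjugacy, and each has $2^{O(tw\log n)}$ generating $t$-tuples. Hence there are $2^{O(tw\log n)}$ possibilities for the module $U$.

Finally, $U$ determines the rational representation. Indeed, any two of our representations factor through a common finite group $K$ of order prime to $q$. For lattices $X_1,X_2$ in them, averaging over $K$ shows that the rank of $\Hom_K(X_1,X_2)$ equals the dimension of $\Hom_K(X_1/qX_1,X_2/qX_2)$. The reductions are semisimple, so this dimension is positive if they share a constituent.
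\end{proof}

\end{document}
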